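\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bH}{\mathbb H^{d+1}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\gd}{\delta}
\newcommand{\gs}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\sP}{\mathscr P}
\newcommand{\sO}{\mathscr O}
\newcommand{\sC}{\mathscr C}
\newcommand{\sU}{\mathscr U}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fN}{\mathfrak N}
\newcommand{\bk}{\backslash}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Spheres of a Single Bend]{The Spheres of a Single Bend in Integral Kleinian Packings}
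\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sP$ be a bounded integral Kleinian sphere packing in $\R^d$, $d\ge5$, with residual set of dimension $\gd$. We prove that the number of spheres of bend exactly $n$ is asymptotic to a singular series times $n^{\gd-1}$, and that these spheres equidistribute in the residual set. Both statements hold as $n\to\infty$ through all admissible numbers, with no exceptional set.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Here is a typical example of the packings we study. Take all integer solutions of
$$x_1^2+\dots+x_{d+1}^2-x_0^2=1$$
congruent mod $3$ to a given one. Any two have inner product $\equiv1\pmod 9$, so the hyperplanes orthogonal to them in hyperbolic space $\bH$ are disjoint. Choose a component of the complement of these hyperplanes. Its walls cut out disjoint open balls with dense union in $\partial\bH=\R^d\cup\{\infty\}$. If a rational point inside one ball is moved to $\infty$, then after rescaling every ball has an integer as its \emph{bend}, or inverse signed radius.

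In general, an infinite family $\sP$ of disjoint open round balls with dense union is a \emph{Kleinian packing} if the complement $\Lambda$ of the union is the limit set of a geometrically finite group $\G$. We identify the balls with their boundary spheres. The packing is \emph{integral} if all bends $b(S)$ are integers, and \emph{bounded} if one ball contains $\infty$. The Apollonian and Soddy packings are examples, as are the integral crystallographic packings of Kontorovich and Nakamura \cite{KN}. Kapovich and Kontorovich \cite{KK} introduced the general notion and constructed integral examples in every dimension.

Our question is: how many spheres of $\sP$ have bend exactly $n$, and where are they? Write
$$r(n):=\#\{S\in\sP:b(S)=n\},$$
and let $x_S$ be the center of $S$. Call $n$ \emph{admissible} if, for each $q$, some bend is congruent to $n$ mod $q$.

On average over $n$ the answer is known. The number of spheres with $b(S)\le X$ is asymptotic to a multiple of $X^\gd$, where $\gd=\dim\Lambda$; see \cite{KO,OS,Kim,MO,KL}. This suggests that $r(n)$ has order $n^{\gd-1}$ for admissible $n$. Kontorovich \cite{Kon} gives this heuristic as the reason to expect a local-global principle. It is also natural to expect these spheres to be distributed according to the Patterson--Sullivan measure $\omega$, the $\gd$-conformal probability measure on $\Lambda\subset\R^d$. We prove both predictions for each individual $n$ when $d\ge5$.

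\begin{thm}[The Single Bend Theorem]\label{thm:main}
Let $\sP$ be a bounded integral Kleinian sphere packing in $\R^d$, $d\ge5$. There are a constant $\kappa>0$ and a singular series $\fS(n)$, with $\fS(n)\asymp1$ for admissible $n$ and $\fS(n)=0$ otherwise, having the following property. For each polynomial $f$ on $\R^d$ there is an $\eta>0$ such that, for every $n\ge1$,
$$
\sum_{\substack{S\in\sP\\ b(S)=n}}f(x_S)
=\kappa\,\fS(n)\,n^{\gd-1}\int f\,d\omega+O\big(n^{\gd-1-\eta}\big).
$$
\end{thm}

Taking $f=1$, and then using the density of polynomials, we obtain

\begin{cor}\label{cor:main}
As $n\to\infty$ through the admissible numbers,
$$r(n)\sim\kappa\,\fS(n)\,n^{\gd-1},$$
and the centers of the spheres of bend $n$ become equidistributed with respect to $\omega$.
\end{cor}

The second assertion is an analogue, on a fractal, of Linnik's problem for integer points on spheres. Since no $n$ is excluded, one may sum the theorem over any sequence of bends, however sparse, such as the cubes or the powers of two. The corollary also implies that $r(n)>0$ for all large admissible $n$, a strong local-global principle of the kind conjectured by Jones \cite[\S7]{Jon}.

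That principle was proved for Soddy packings in \cite{Kon}, and the method was extended to orthoplicial packings by Dias \cite{Dia} and Nakamura \cite{Nak}. These proofs use an orbit of the stabilizer of one sphere, which is a congruence lattice. Such an orbit has only about $X^{d-1}$ spheres of bend at most $X$, so it does not see the main term in $r(n)$. For circle packings there are density-one theorems \cite{BK14,FSZ}, while the full principle can fail \cite{HKRS}. In the related problem of Zaremba, the recent work of Shkredov \cite{Shk} and Zhang \cite{Zha} treats every denominator, but does not give an asymptotic formula.

Our method does not reach $d\le4$. In particular, it leaves open the asymptotics of an individual $r(n)$ in Soddy's own packings.

\medskip
For the proof, we detect $b(S)=n$ with the delta symbol, which uses moduli $q\le\sqrt n$. Cutting the geodesic from $\infty$ to $S$ in the middle writes the bend as an inner product $\ip wv$ of two vectors of size $\sqrt n$. This bilinear use of a thin group goes back to Bourgain and Kontorovich \cite{BK10}, who average over $n$. Three estimates let us dispense with that average.

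First, vectors on a quadric that are congruent mod $q$ repel each other, as in Sarnak and Xue \cite{SX}. This gives a saving $q^{-\gd}$ at all moduli up to $\sqrt n$, even when $\G$ has cusps. Second, $w$ lies on a cone and $v$ on a hyperboloid mod $q$, and this saves a further $q^{1/2}$ beyond Kloosterman's refinement. These two estimates prove the theorem whenever $\gd>d/2+2$. Third, every Kleinian packing with $d\ge5$ has $\gd>d-1/2$, which at $d=5$ is exactly what is needed.

\subsection*{Notation}
We put $D=d+2$ and $e(x)=e^{2\pi ix}$, and write $c_q(m)=\sum_{a\bmod q}^*e(am/q)$ for the Ramanujan sum. By linearity we take $f(x)=x^\alpha$ to be a monomial, and we assume $n$ is large. Implied constants, and the large constant $C$, may depend on $\sP$, $f$, $\eps$ and fixed auxiliary choices, but never on $n$ or $q$.

\section{Preliminaries}

\subsection{Coordinates}
Give $V=\R\times\R\times\R^d$ the form $\ip vv=|p|^2-bb^*$, where $v=(b,b^*,p)$. Represent the sphere with center $x_v$ and signed radius $r_v$, and the point $(x,h)$ of upper half-space, by
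$$v=r_v^{-1}(1,|x_v|^2-r_v^2,x_v),\qquad z=-h^{-1}(1,|x|^2+h^2,x).$$
Then $\ip vv=1$, $\ip zz=-1$, and
\begin{equation}\label{eq:zv}
\ip zv=\frac{|x-x_v|^2+h^2-r_v^2}{2hr_v}
\end{equation}
is the $\sinh$ of the signed distance from $z$ to the hyperplane $\Pi_v$ spanned by the sphere. With $w_0=(0,-2,0)$ and $e_1,\dots,e_d$ the standard basis of $\R^d$,
$$\ip{w_0}v=b(v),\qquad \ip{e_k}v=b(v)\,x_{v,k},\qquad \ip z{w_0}=-1/h.$$

Let $\sO\subset V$ represent the spheres of $\sP$, and put the origin at the center of the bounding sphere. Distinct $u,v\in\sO$ have $\ip uv\le-1$. The convex hull of $\Lambda$ is
$$\sC=\{z\in\bH:\ip zv\ge0\text{ for all }v\in\sO\},$$
and $\sC_R$ denotes its closed $R$-neighborhood.

Passing to finite index, we take $\G$ torsion-free and orientation preserving. Then $\infty\notin\Lambda$ has trivial stabilizer. Geometric finiteness implies that $\sO$ is a finite union of orbits $\G v_i$, and that $\G\bk\sC$ has totally geodesic boundary of finite area. Since $\Lambda$ contains spheres, $d-1\le\gd<d$. By Sullivan \cite{Su84,Su87}, the Poincar\'e series of $\G$ diverges at $\gd$, and the bottom of the spectrum of $-\Delta$ on $L^2(\G\bk\bH)$ is a simple eigenvalue $\gd(d-\gd)$, with eigenfunction
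\begin{equation}\label{eq:phi0}
\phi_0(z)=\int\ip z{(1,|x|^2,x)}^{-\gd}\,d\omega(x).
\end{equation}

As $\Lambda$ lies in no proper subsphere, $\G$ is Zariski dense in $\mathrm{SO}(V)$. So $\G w_0$ and $\sO$ both span $V$, and they pair integrally. Hence the $\Z$-span $M$ of $\G w_0$ is a lattice, and $\sO$ lies in its dual $M^\vee$. A $\G$-invariant quadratic form is unique up to scale, and $\ip vv=1$ on $\sO$, so our form is rational on $M^\vee$ and on $M$ (compare \cite{KK}). Fix $D_0\ge1$ with $D_0\ip\cdot\cdot$ integral on both lattices. Let $\G(q)$ be the kernel of the action of $\G$ on $M/qM$. Call a prime $p$ \emph{good} if it is odd, $M\otimes\Z_p$ is self-dual, and $w_0\notin pM$. All but finitely many primes are good.

Each $z\in\bH$ defines a Euclidean norm $\|u\|_z^2=\ip uu+2\ip uz^2$, and identifies $\partial\bH$ with the unit sphere of $z^\perp$. There the ball of $v$ is a cap with some center $\zeta_v$ and angular radius $\rho_v$, and $w\in\G w_0$ is a point $\zeta_w$. Explicitly,
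\begin{equation}\label{eq:visual}
v=-\frac{z\cos\rho_v+\zeta_v}{\sin\rho_v},\qquad w=|\ip wz|\,(z+\zeta_w).
\end{equation}
Put
$$P_\gs(z):=\sum_{v\in\sO}\|v\|_z^{-\gs}.$$
The caps are disjoint and $\|v\|_z\asymp1/\sin\rho_v$, so $P_d(z)\ll1$ uniformly in $z$.

\subsection{The dimension}
We need a lower bound for the ratio of volume to boundary area. Sharper bounds of this type are due to Miyamoto \cite{Miy}, but a simple one suffices.

\begin{lem}\label{lem:dim}
If $d\ge5$, then $\gd>d-\frac12$. In particular $\gd>\frac d2+2$.
\end{lem}
\begin{proof}
Fix $v\in\sO$ and $x\in\Pi_v$, and let $z=x\cosh\ell+v\sinh\ell$ with $\ell>0$. For $u\in\sO$, $u\ne v$, put $t=-\ip uv\ge1$ and $s_u(x)=\ip xu/t$. Then
$$\ip zu=t\cosh\ell\,\big(s_u(x)-\tanh\ell\big).$$
Letting $\ell\to\infty$ shows that the sets $\{s_u<1\}\subset\Pi_v$ are pairwise disjoint. If $t>1$, then $s_u$ is a multiple of the $\cosh$ of the distance to a point. If $t=1$, it is the exponential of a Busemann function. In either case, modulo the stabilizer of $(u,v)$, the area of $\{s_u\le s\}$ is at most $s^{d-1}$ times that of $\{s_u<1\}$, for $0<s<1$.

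So if $\tau=\tanh\ell<\frac12$, a proportion at least $1-(2\tau)^{d-1}$ of the boundary of $\G\bk\sC$ has $s_u(x)>2\tau$ for all $u$. For such $x$ we get $\ip zu>\sinh\ell=\ip zv$. Thus $z\in\sC$, and $x$ is its unique nearest boundary point. As $\cosh^d\ell\,d\ell=(1-\tau^2)^{-D/2}d\tau$, the ratio of the volume of $\G\bk\sC$ to its boundary area is at least
$$
\int_0^{1/2}(1-16\tau^4)\Big(1+\frac72\tau^2+\frac{63}8\tau^4\Big)d\tau
=\frac25+\frac1{12}+\frac7{320}>\frac12 .
$$

Now take the test function $\cosh^{-d-1}(\dist(z,\sC))$, and put
$$I=\int_0^\infty\cosh^{-d-2}\ell\,d\ell\le\int_0^\infty\cosh^{-7}\ell\,d\ell=\frac{5\pi}{32}<\frac12.$$
Outside $\sC$, per unit of boundary area, its square has integral $I$ and its squared gradient has integral $(d+1)^2I/(d+3)$. Hence
$$\gd(d-\gd)\le\frac{(d+1)^2}{d+3}\cdot\frac I{\frac12+I}<\frac{(d+1)^2}{2(d+3)}\le\frac12\Big(d-\frac12\Big),$$
the last inequality being equivalent to $d\ge5$. Since $\gd>d/2$, the lemma follows.
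\end{proof}

\subsection{Counting in progressions}
By He and de Saxc\'e \cite{HS}, a finitely generated subgroup of $\mathrm{SL}_D(\Z)$ with absolutely simple Zariski closure expands modulo all integers $q$. The transfer principle of Bourgain, Gamburd and Sarnak \cite{BGS} (see \cite[\S11]{Kim} for higher dimensions) then gives a uniform spectral gap. That is, for some $0<\eta_0<1$ and all $q$, the only spectrum of $-\Delta$ on $L^2(\G(q)\bk\bH)$ below $(\gd-\eta_0)(d-\gd+\eta_0)$ is the simple eigenvalue $\gd(d-\gd)$.

The next proposition is of a known type, see \cite{MO,KL}. We derive the form we need by Selberg's resolvent argument.

\begin{prop}\label{prop:count}
The series $P_\gs(z)$ converges for $\gs>\gd$. There are constants $\kappa_i>0$, independent of $f$, and $\eta_1>0$ such that the following holds. If $a$ is a $\G(q)$-invariant function on $\sO$ with $|a|\le1$, and $G$ is smooth and supported in $[\frac12,2]$, then
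\begin{multline*}
\sum_{v\in\sO}a(v)f(x_v)\,G\Big(\frac{b(v)}n\Big)\\
=\kappa(a)\,n^\gd\int f\,d\omega\int G(u)u^{\gd-1}du+O\big(q^C\|G\|\,n^{\gd-\eta_1}\big).
\end{multline*}
Here $\|G\|=\max_{j\le C}\|G^{(j)}\|_\infty$, and $\kappa(a)=\sum_i\kappa_i\bar a_i$, where $\bar a_i$ is the mean of $a(\g v_i)$ over $\g\in\G/\G(q)$.
\end{prop}
\begin{proof}
Fix a smooth $\chi\ge0$ with $\chi(y)=0$ for $y\le1$ and $\chi(y)=1$ for $y\ge2$. Put
$$E_s(z)=\sum_va(v)\chi(y)y^{-s},\qquad y=\ip zv.$$
On functions of $y$ the Laplacian is $(1+y^2)\partial_y^2+(d+1)y\partial_y$, so
$$(\Delta+s(d-s))\,y^{-s}=s(s+1)y^{-s-2}.$$
For $\gs>d$, the sum $\sum_{y\ge1}y^{-\gs}$ is bounded because $P_d\ll1$, and it is integrable on $\G\bk\bH$ by unfolding. Hence $E_s\in L^2(\G(q)\bk\bH)$ for $\Re s>d$, while $F_s=(\Delta+s(d-s))E_s$ extends holomorphically to $\Re s>d-2$ with values in $L^2\cap L^\infty$.

Thus $E_s=(\Delta+s(d-s))^{-1}F_s$ continues to $\Re s\ge\gd-\eta_0/2$, with at most a simple pole at $\gd$. Away from that point, $\|E_s\|_2\ll q^C|s|^2$ in vertical strips. By elliptic regularity the continuation also holds pointwise. Landau's theorem, applied with $a=1$, shows that $P_\gs$ converges for $\gs>\gd$. In particular, $O(n^{\gd+\eps})$ spheres have bend $O(n)$.

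Since $\phi_0$ is $\G$-invariant, the residue at $\gd$ depends only on the $\G$-average of $a$, so it has the form $\kappa(a)\phi_0$. To see that $\kappa_i>0$, take $o\in\Pi_{v_i}$. For $u\in\G v_i$, the sum of $e^{-\gd\dist(z,\g o)}$ over $\g$ with $\g v_i=u$ is $O(\|u\|_z^{-\gd})$, because $\gd>d-1$. The Poincar\'e series diverges at $\gd$, so the series over $\G v_i$ does too, and it must have a pole there.

Now let $z$ be the point $(0,Y)$ with $Y$ large. On the unit ball about $z$ we have $E_s=\sum'a(v)y^{-s}$, where the bounding sphere is omitted. This ball maps to $\G\bk\bH$ with bounded multiplicity, and on it each derivative of $F_s$ is $O(|s|^C)$. By interior elliptic estimates, each derivative of $E_s$ at $z$ is $O((q|s|)^C)$ away from the pole, uniformly in $Y$.

Extend $E_s$ off the hyperboloid by homogeneity of degree $-s$, and apply $\partial^\alpha$ in the directions $e_k$, which are unit vectors in $z^\perp$. It follows that
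$$\sum{}'a(v)\,x_v^\alpha\,\big(b(v)/y\big)^{|\alpha|}\,y^{-s}$$
has the same continuation and bounds. By \eqref{eq:phi0}, its residue is
$$\kappa(a)\int x^\alpha\Big(\frac{|x|^2+Y^2}{2Y}\Big)^{-\gd-|\alpha|}d\omega(x).$$
By \eqref{eq:zv}, $y=\frac12Yb(v)(1+O(Y^{-2}))$. Apply Mellin inversion to $G(2y/(Yn))$ and move the contour to $\Re s=\gd-\eta_0/2$. This gives the stated main term, with error
$$\ll\|G\|\big(Y^{-2}n^{\gd+\eps}+(qY)^Cn^{\gd-\eta_0/2}\big).$$
Take $Y$ to be a small power of $n$.
\end{proof}

\subsection{The singular series}
Let $\kappa=\sum_i\kappa_i$. Define a probability measure $\nu$ on $\widehat\Z$ by $\int F\,d\nu=\kappa(F\circ b)/\kappa$ for periodic $F$. Since every $\kappa_i>0$, an integer is admissible exactly when it lies in the support of $\nu$. Put
$$\fS_q(n)=\int c_q(m-n)\,d\nu(m),\qquad\fS(n)=\sum_{q\ge1}\fS_q(n).$$

\begin{lem}\label{lem:sing}
We have $\fS_q(n)\ll q^{-2+\eps}$. Moreover $\fS(n)\asymp1$ if $n$ is admissible, and $\fS(n)=0$ otherwise.
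\end{lem}
\begin{proof}
By strong approximation \cite{Wei}, the closure of $\G$ in $\mathrm{GL}(M\otimes\widehat\Z)$ contains the image of a compact open subgroup $\prod_pK_p$ of the finite adelic spin group. Each $K_p$ has open orbits on the quadric $X_p=\{v\in M^\vee\otimes\Z_p:\ip vv=1\}$, and is transitive on it for all large $p$. So the closure of $\sO$ is a finite union of $\prod K_p$-orbits, and $\nu$ is the image under $b$ of a positive combination of their invariant measures.

The map $b:X_p\to\Z_p$ is a submersion, since the null vector $w_0$ is never proportional to $v$. Hence the image of each $p$-adic orbit measure has a locally constant density. For good $p$ the map is also a submersion mod $p$, so the density $\gs_p(m)$ coming from all of $X_p$ depends only on $m$ mod $p$. Over $\F_p$, the fiber of $b$ has $p^d$ points if $m\ne0$, and $p^d+O(p^{(d+1)/2})$ points if $m=0$. Therefore $\gs_p(m)=1+O(p^{-2})$.

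So for a suitable $q_0$, the measure $\nu$ has density $\gs_0(m)\prod_{p\nmid q_0}\gs_p(m)$, where $\gs_0\ge0$ has period $q_0$ and the product is $\asymp1$. The term $\fS_q(n)$ is the part of the Fourier series of this density with denominator $q$. It vanishes unless $q=q'q''$, with $q'\mid q_0$ and $q''$ squarefree and prime to $q_0$. In that case it equals $\fS_{q'}(n)\prod_{p\mid q''}(\gs_p(n)-1)$. The bound follows, and $\fS(n)$ is the value of the density at $n$.
\end{proof}

\section{Bends as Values of a Bilinear Form}

Fix a smooth $\Phi$ supported in $[\frac12,\frac32]$ with $\Phi(1)=1$. In this section we bound
\begin{equation}\label{eq:S}
T(q,\xi):=\sum_{v\in\sO}f(x_v)\,\Phi\Big(\frac{b(v)}n\Big)\,c_q\big(b(v)-n\big)\,e\Big(\frac{\xi b(v)}n\Big)
\end{equation}
for all $q\le\sqrt n$ and $\xi\in\R$.

\subsection{Spacing of congruent vectors}
Fix $\gs\in(\gd,d)$ and $R\ge1$. For $z\in\sC_R$ the radii $\rho_v$ are bounded away from $\pi$, so $\rho_v\asymp\|v\|_z^{-1}$. Since $\Lambda$ has measure zero, its $\rho$-neighborhood in the unit sphere of $z^\perp$ has volume
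\begin{equation}\label{eq:nbhd}
\ll\sum_v\min(\rho_v^d,\ \rho\,\rho_v^{d-1})\ll\rho^{d-\gs}P_\gs(z).
\end{equation}
A point of $\sC_R$ at distance $\ell$ from $z$ lies in a direction within $O(e^{-\ell})$ of $\Lambda$. So, in polar coordinates, \eqref{eq:nbhd} gives
\begin{equation}\label{eq:ball}
\vol\{z'\in\sC_R:\dist(z,z')\le1+\log L\}\ll L^\gs P_\gs(z)\qquad(L\ge1).
\end{equation}
The function $P_\gs$ can be unbounded in a cusp, but it grows slowly.

\begin{lem}\label{lem:cusp}
The function $P_\gs^3$ is integrable on $\G\bk\sC_R$.
\end{lem}
\begin{proof}
The function $P_\gs$ is locally bounded, and $\G\bk\sC_R$ is the union of a compact set and finitely many cusp regions \cite{Bow}. In this proof only, use coordinates with a cusp at $\infty$. Its stabilizer acts cocompactly on $\Lambda\setminus\{\infty\}$ and on some $k$-plane, and these two sets lie within bounded distance of each other.

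We have $k\ge d-1$. Otherwise the points far from the plane would form a connected set, and so would lie in one ball of $\sP$. That ball would be a half-space, and its boundary could not lie in $\Lambda$. It also follows that, apart from at most two half-spaces, the balls have bounded radii.

By cocompactness, the sum of $r_v^\gs$ over the spheres centered in any unit cube is $O(1)$. So for large $h$, \eqref{eq:zv} gives
$$P_\gs(x,h)\ll1+\int_{\R^d}\Big(\frac h{|x'|^2+h^2}\Big)^\gs dx'\ll h^{d-\gs}\le h^{1/2}.$$
The cross-section of $\G\bk\sC_R$ at height $h$ has Euclidean volume $O(h^{d-k})=O(h)$. Finally, $\int_1^\infty h^{3/2}\cdot h\cdot h^{-d-1}dh<\infty$.
\end{proof}

Let $\sU$ be either $\sO$ or $\G w_0$. Congruence mod $q$ refers to $qM^\vee$ in the first case, and to $qM$ in the second.

\begin{lem}\label{lem:space}
Let $z\in\sC_R$ and $1\le q\le X$. The number of $u\in\sU$ with $\|u\|_z\asymp X$ in a given class mod $q$ is $O\big((X/q)^\gs P_\gs(z)\big)$.
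\end{lem}
\begin{proof}
First, $\zeta_u$ is within $O(1/X)$ of $\Lambda$. For $u\in\sO$ this holds because $\rho_u\asymp1/X$. For $u=\g w_0$, let $v$ be the image under $\g$ of the bounding sphere, and let $\vartheta<\rho_v$ be the angle between $\zeta_u$ and $\zeta_v$. Since $\ip uv$ is a constant, \eqref{eq:visual} gives
$$\rho_v-\vartheta\ll\frac{\cos\vartheta-\cos\rho_v}{\sin\rho_v}\ll\frac1X.$$

Next let $u\ne u'$ be two of the vectors counted. The number $\ip{u-u'}{u-u'}$ lies in $q^2D_0^{-1}\Z$. It is nonzero, since the balls of $\sP$ are disjoint and distinct vectors of $\G w_0$ are not proportional. So \eqref{eq:visual} gives
$$q^2\ll\ip{u-u'}{u-u'}\ll1+X^2|\zeta_u-\zeta_{u'}|^2,$$
and the term $1$ may be omitted for null vectors. For spheres we also have $|\zeta_u-\zeta_{u'}|\gg1/X$ by disjointness. In all cases $|\zeta_u-\zeta_{u'}|\gg q/X$. Now compare volumes, using \eqref{eq:nbhd} with $\rho\asymp q/X$.
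\end{proof}

\begin{lem}\label{lem:pairs}
Let $L\ge1$ and $qL\le X$. Let $N_\sU(z)$ be the number of pairs $u,u'\in\sU$ with
$$\|u\|_z\asymp\|u'\|_z\asymp X,\qquad u\equiv u'\pmod q,\qquad|\zeta_u-\zeta_{u'}|\ll1/L.$$
Then $\int_{\G\bk\sC_R}N_\sU(z)\,dz\ll X^{2\gs}(qL)^{-\gs}$.
\end{lem}
\begin{proof}
Given such a pair, choose $\zeta\in\Lambda$ within $O(1/X)$ of $\zeta_u$. Let $z_1$ be the point at distance $\log L$ from $z$ in the direction $\zeta$. By convexity, $z_1\in\sC_R$. By \eqref{eq:visual}, $\|u\|_{z'}\asymp\|u'\|_{z'}\asymp X/L$ for all $z'$ in the unit ball about $z_1$. Apply Lemma \ref{lem:space} at $z'$, with modulus $1$ to count $u$ and modulus $q$ to count $u'$. This gives
$$N_\sU(z)\ll\Big(\frac XL\Big)^{\gs}\Big(\frac X{qL}\Big)^\gs
\int_{\substack{z'\in\sC_{R+1}\\ \dist(z,z')\le1+\log L}}P_\gs(z')^2\,dz'.$$
Integrate over $z\in\G\bk\sC_R$ and interchange $z$ and $z'$. By \eqref{eq:ball}, the double integral is $O\big(L^\gs\int_{\G\bk\sC_{R+1}}P_\gs^3\big)$. This is $O(L^\gs)$ by Lemma \ref{lem:cusp}.
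\end{proof}

\subsection{The form modulo $q$}
Let $\fN(q)$ be the $\ell^2$ operator norm of the matrix
$$\big(c_q(\ip wv-n)\big)_{w,v},$$
where $w$ and $v$ run over the residue classes mod $q$ of $\G w_0$ and $\sO$. For coprime $q,q'$, the matrix for $qq'$ is a submatrix of the tensor product of those for $q$ and $q'$. So $\fN(qq')\le\fN(q)\fN(q')$.

\begin{lem}\label{lem:norm}
For every prime power $q$ we have $\fN(q)\ll q^{(D+1)/2}$. For every good prime $p\nmid n$ we have $\fN(p)\ll p^{D/2}$.
\end{lem}
\begin{proof}
Given coefficients $A(w)$ and $B(v)$, put $\widehat A(y)=\sum_wA(w)e(\ip wy/q)$ for $y\in M^\vee/qM^\vee$. The bilinear form equals
$$\sum_{a\bmod q}^*\ \sum_vB(v)\,e(-an/q)\,\widehat A(av).$$
If $av\equiv a'v'$, then $D_0a^2\equiv D_0a'^2\pmod q$. As $q$ is a prime power, each $y$ therefore equals $av$ in $O(1)$ ways. The first bound follows from Cauchy--Schwarz and Plancherel.

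For the second, enlarge the index sets to all nonzero null $w\in\F_p^D$ and all $v\in\F_p^D$ with $\ip vv=1$. Since $p\nmid n$, expanding in multiplicative characters gives
$$c_p(m-n)=\frac p{p-1}\sum_{\chi\ne1}\bar\chi(n)\chi(m)-\frac{c_p(m)}{p-1}.$$
By the argument just given, the last term contributes $O(p^{(D-1)/2})$.

Let $T_\chi$ be the matrix $(\chi(\ip wv))$. Consider $F(y)=\sum_wA(w)\chi(\ip wy)$ on all of $\F_p^D$. Expanding $\chi$ by Gauss sums gives $\|F\|_2^2\le p^{D+1}\|A\|_2^2$. But $|F|$ is invariant under scaling, and each line contains at most two of our $v$. So
$$\sum_v|F(v)|^2\le\frac2{p-1}\,\|F\|_2^2,\qquad\text{whence}\qquad\|T_\chi\|\ll p^{D/2}.$$

It remains to sum over $\chi$ without loss. Scaling $w$ shows that $T_\chi^*T_\psi=0$ for $\chi\ne\psi$. In the other order,
$$T_\chi T_\psi^*(w,w')=\sum_v\chi(\ip wv)\,\bar\psi(\ip{w'}v)$$
is invariant under isometries. Let $\lambda\in\F_p^\times$. By Witt's theorem, some isometry takes the null vectors $(w,w')$ to $(\lambda w,\lambda^{-1}w')$ if they are independent, and to $(\lambda w,\lambda w')$ if they are proportional. Hence $T_\chi T_\psi^*=0$ unless $\psi=\chi^{\pm1}$.

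So the characters split into two sets, within each of which the $T_\chi$ have mutually orthogonal ranges, and so do their adjoints. Therefore $\|\sum_{\chi\ne1}\bar\chi(n)T_\chi\|\le2\max_{\chi\ne1}\|T_\chi\|\ll p^{D/2}$.
\end{proof}

\subsection{The main estimate}

\begin{prop}\label{prop:minor}
For $q\le\sqrt n$, $\xi\in\R$ and $L=1+|\xi|$,
$$T(q,\xi)\ll n^{\gd+\eps}\,\fN(q)\,L^{D/2}\min(qL,\sqrt n)^{-\gd}.$$
\end{prop}
\begin{proof}
\emph{Step 1: cutting in the middle.}
Put $X=\sqrt n$. Fix $\varphi\in C_c^\infty(0,\infty)$ with $\varphi\ge0$ and $\varphi=1$ on $[\frac1{10},10]$. Let $v$ have bend $un$, with $u\in[\frac12,\frac32]$. By \eqref{eq:zv} and a change of scale,
$$\int_{\bH}\varphi\Big(\frac{-\ip z{w_0}}X\Big)\varphi\Big(\frac{\ip zv}X\Big)dz=\Omega(u),$$
where
$$\Omega(u)=\iint\varphi\Big(\frac1h\Big)\,\varphi\Big(\frac{u(|x|^2+h^2)}{2h}-\frac1{2unh}\Big)\frac{dx\,dh}{h^{d+1}}.$$
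Here $\Omega\gg1$ and its derivatives are bounded, uniformly in $n$. So $g(u)=\Phi(u)u^{-|\alpha|}/\Omega(u)$ has bounded derivatives.

The points $z$ that contribute have height $\asymp1/X$, and lie within Euclidean distance $O(1/X)$ of the sphere $v$, which is part of $\Lambda$. Hence they lie in $\sC_R$ for a fixed $R$. Insert the integral over $\sC_R$ into \eqref{eq:S} and fold it by $\G$. Writing $w=\g w_0$, we obtain
$$T(q,\xi)=\int_{\G\bk\sC_R}T_z\,dz,$$
where
\begin{multline*}
T_z=\sum_{\g\in\G}\sum_{v\in\sO}\varphi\Big(\frac{-\ip zw}X\Big)\varphi\Big(\frac{\ip zv}X\Big)\,
g\Big(\frac{\ip wv}n\Big)\prod_k\Big(\frac{\ip{\g e_k}v}n\Big)^{\alpha_k}\\
\times c_q\big(\ip wv-n\big)\,e\Big(\frac{\xi\ip wv}n\Big).
\end{multline*}
In this sum $w$ determines $\g$, and $\|w\|_z\asymp\|v\|_z\asymp X$. The point $\g^{-1}z\in\sC_R$ has height $\asymp1/X$ and bounded horizontal coordinates, so also $\|\g e_k\|_z\ll X$.

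\emph{Step 2: separating the variables.}
Use coordinates that are orthonormal for $\|\cdot\|_z$, with $z$ as one basis vector, and reverse the sign of that coordinate for $v$. Then $\ip wv/n=x\cdot y$, where $x$ and $y$ are the coordinate vectors of $w/X$ and $v/X$. Both are bounded. Write
$$x=i/L+x',\qquad y=j/L+y',\qquad i,j\in\Z^D,\quad x',y'\in[0,1/L)^D.$$
Then
$$e(\xi x\cdot y)=e\Big(\frac{\xi\,i\cdot j}{L^2}\Big)\,e\Big(\xi x'\cdot y+\frac iL\cdot\xi y'\Big).$$
The second factor, the factor $g(x\cdot y)$ and the product over $k$ are smooth functions, with bounded derivatives, of two bounded vectors: $(x,i/L,\xi x',(\g e_k/X)_k)$, which depends only on $w$, and $(y,\xi y')$, which depends only on $v$. Expand their product in a Fourier series on a fixed box. At a bounded cost, this reduces $T_z$ to sums
$$\sum_{\|w\|_z\asymp X}\ \sum_{\|v\|_z\asymp X}A(w)B(v)\,c_q\big(\ip wv-n\big)\,e\Big(\frac{\xi\,i\cdot j}{L^2}\Big),\qquad|A|,|B|\le1.$$

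\emph{Step 3: the operator norm.}
The kernel now depends only on $(w\bmod q,\,i)$ and $(v\bmod q,\,j)$. It is the tensor product of the matrix defining $\fN(q)$ with $D$ copies of
$$\big(e(\xi kl/L^2)\big)_{|k|,|l|\ll L}.$$
This last matrix has norm $O(L^{1/2})$. That is trivial for $|\xi|\le1$, and otherwise follows from the large sieve, since $|\xi|/L^2\asymp1/L$.

Group the coefficients according to $(w\bmod q,\,i)$ and $(v\bmod q,\,j)$. Two vectors in one group are congruent, and their directions differ by $O(1/L)$. So
$$T_z\ll\fN(q)\,L^{D/2}\,N_{\G w_0}(z)^{1/2}N_\sO(z)^{1/2},$$
where $N_\sU$ is as in Lemma \ref{lem:pairs}, with $\min(L,X/q)$ in place of $L$. Integrate over $z$, and apply Cauchy--Schwarz and that lemma with $\gs=\gd+\eps$.
\end{proof}

\section{Proof of the Single Bend Theorem}

\subsection{The delta symbol}
We use the delta symbol of Duke, Friedlander and Iwaniec \cite{DFI}, in the form given by Heath-Brown \cite[Theorem 1, Lemmas 5 and 9]{HB}. For $Q>1$ and $m\in\Z$,
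$$\mathbf 1_{\{m=0\}}=\frac{C_Q}{Q^2}\sum_{q\ge1}c_q(m)\,h\Big(\frac qQ,\frac m{Q^2}\Big),\qquad C_Q=1+O(Q^{-1}).$$
The function $h(t,y)$ is smooth, and vanishes unless $t\le\max(1,2|y|)$. For $t\le1$ and any fixed $k,N\ge0$ and $F\in C_c^\infty(\R)$, it satisfies
\begin{gather}
\partial_y^kh(t,y)\ll t^{-1-k}\big(t^N+\min(1,t/|y|)^N\big),\label{eq:h1}\\
\int F(y)h(t,y)\,dy=F(0)+O(t).\label{eq:h2}
\end{gather}

Take $Q=\sqrt n$, and write
$$\Phi(u)\,h(q/Q,u-1)=\int_\R p_q(\xi)e(\xi u)\,d\xi.$$
This vanishes unless $q\le Q$. With $L=1+|\xi|$ as before, \eqref{eq:h1} and integration by parts give
\begin{equation}\label{eq:pq}
p_q(\xi)\ll_N(1+qL/Q)^{-N}.
\end{equation}
Since $\Phi(1)^2=1$, we have
\begin{equation}\label{eq:delta}
\sum_{b(v)=n}f(x_v)=\frac{C_Q}n\sum_{q\le Q}\int_\R p_q(\xi)\,T(q,\xi)\,d\xi.
\end{equation}
We split this according to whether $qL$ exceeds $Q_0$, a small power of $n$.

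\subsection{The range $qL>Q_0$}
Define $\theta$ by $\gd=D/2+1+2\theta$. By Lemma \ref{lem:dim}, $\theta>0$. By \eqref{eq:pq},
$$p_q(\xi)\min(qL,Q)^{-\gd}\ll(qL)^{-\gd}.$$
So Proposition \ref{prop:minor} bounds the contribution of this range to \eqref{eq:delta} by
$$\ll n^{\gd-1+\eps}\,Q_0^{-\theta}\sum_{q\ge1}\frac{\fN(q)}{q^{D/2+1+\theta}}\int_\R L^{-1-\theta}d\xi.$$
The sum over $q$ is at most the corresponding Euler product. By Lemma \ref{lem:norm}, the factor at a good prime $p\nmid n$ is
$$1+O\Big(p^{-1-\theta}+\sum_{k\ge2}p^{-k(1/2+\theta)}\Big)=1+O(p^{-1-\theta}).$$
Each remaining factor is $O(1)$, so together they are $O(n^\eps)$. This range therefore contributes
\begin{equation}\label{eq:minor}
O\big(n^{\gd-1+2\eps}Q_0^{-\theta}\big).
\end{equation}

\subsection{The range $qL\le Q_0$}
The function $a(v)=c_q(b(v)-n)/q$ is $\G(q)$-invariant and bounded by $1$. Proposition \ref{prop:count}, with $G(u)=\Phi(u)e(\xi u)$, gives
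$$T(q,\xi)=\kappa\,\fS_q(n)\,J(\xi)\,n^\gd\int f\,d\omega+O\big(Q_0^Cn^{\gd-\eta_1}\big),$$
where $J(\xi)=\int\Phi(u)e(\xi u)u^{\gd-1}du\ll L^{-2}$. The error terms contribute $O(Q_0^{C+2}n^{\gd-1-\eta_1})$ to \eqref{eq:delta}.

By Lemma \ref{lem:sing}, the main term can be extended to all $q\le Q$ and all $\xi\in\R$ at a cost of $O(n^{\gd-1}Q_0^{-1/2})$. By Fourier inversion and \eqref{eq:h2},
$$\int p_q(\xi)J(\xi)\,d\xi=\int\Phi(u)^2\,h(q/Q,u-1)\,u^{\gd-1}du=1+O(q/Q).$$
Using Lemma \ref{lem:sing} again,
$$\sum_{q\le Q}\fS_q(n)\big(1+O(q/Q)\big)=\fS(n)+O(Q^{-1/2}).$$

\subsection{Proof of Theorem \ref{thm:main}}
Combining the last subsection with \eqref{eq:minor} gives
\begin{multline*}
\sum_{b(v)=n}f(x_v)=\kappa\,\fS(n)\,n^{\gd-1}\int f\,d\omega\\
+O\Big(n^{\gd-1}\big(n^{2\eps}Q_0^{-\theta}+Q_0^{-1/2}+Q_0^{C+2}n^{-\eta_1}\big)\Big).
\end{multline*}
Take $Q_0=n^{\eta_1/(C+3)}$, and then take $\eps$ small. The error is $O(n^{\gd-1-\eta})$ for some $\eta>0$. The assertions about $\fS(n)$ are in Lemma \ref{lem:sing}. \qed

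\end{document}
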